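\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\newtheorem{thm}{Theorem}[section]
\newtheorem{defi}[thm]{Definition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{coro}[thm]{Corollary}
\newtheorem{rmk}[thm]{Remark}

\title[Pseudolocality for the Fujita equation]{Pseudolocality and universal estimates for the supercritical Fujita equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a pseudolocality theorem for nonnegative solutions of
\[\partial_tu-\Delta u=u^p,\qquad p>1.\]
It says that an initial bound in a ball persists in a smaller ball for a universal time, whatever the solution does elsewhere. As applications of the theorem and its proof, we show that nonnegative solutions of the Cauchy problem are unique without growth conditions, and that the Morrey estimate assumed in supercritical blow-up analysis holds locally for every nonnegative classical solution. In a bounded convex domain, for every $p>\frac{n+2}{n-2}$, all finite blow-up times are bounded by one constant.

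For $p>5$ we also prove a Morrey estimate whose constant is independent of the solution. It implies that zero is the only nonnegative ancient solution of the Dirichlet problem in a half-space.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

We study nonnegative solutions of the Fujita equation
\begin{equation}\label{F}\tag{F}
\partial_tu-\Delta u=u^p
\end{equation}
in dimension $n\geq3$, chiefly in the supercritical range $p>p_S:=\frac{n+2}{n-2}$.

For $p<p_S$, nonnegative solutions obey universal estimates. The Liouville theorems of Gidas-Spruck \cite{GS1} and Quittner \cite{Q}, together with the doubling method of Pol\'a\v cik-Quittner-Souplet \cite{PQS}, give
\begin{equation}\label{subcritical}
u\leq C(n,p)\,d^{-\frac2{p-1}},
\end{equation}
where $d$ is the parabolic distance to the boundary of the space-time domain of $u$. No information on initial or boundary values is needed.

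For $p\geq p_S$ the estimate \eqref{subcritical} is false, because there are entire steady states. The supercritical theory rests instead on the monotonicity formula of Giga-Kohn \cite{GK} and on the Morrey estimates that follow from it, see Chou-Du-Zheng \cite{CDZ}, Blatt-Struwe \cite{BS}, Souplet \cite{S} and Wang-Wei \cite{WW}. In this framework Wang, Wei and Wu \cite{WWW} characterized the ODE solution among ancient solutions and described the singular set at the blow-up time. These works need an energy bound as an input. It is either derived from the data on the whole domain or, as in \cite{WWW}, imposed as a hypothesis. For radial solutions there are universal bounds away from the origin, see Matano-Merle \cite{MM} and Pol\'a\v cik-Quittner \cite{PQ}. Without symmetry one has the integral bounds of Kaplan \cite{K}, but these hold equally for supersolutions and do not control the energy.

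This paper shows that \emph{nonnegativity can replace this input}. When the energy of a nonnegative solution is large, it behaves like the mass of a mean curvature flow of dimension $n-2\frac{p+1}{p-1}$, in the sense that it cannot cross a shrinking sphere. So it cannot enter a ball instantly, and it cannot stay long in a bounded convex domain. When $p>5$, large energy cannot occur in the interior at all.

\section{Setting and main results}

\subsection{Setting}
We always assume $n\geq3$ and $p>1$, and we put
\[\alpha=\frac2{p-1},\qquad m=2+2\alpha=2\,\frac{p+1}{p-1}.\]
Thus $p>p_S$ means $m<n$, and $p>5$ means $m<3$. The equation is invariant under $u\mapsto r^\alpha u(x_0+rx,t_0+r^2t)$.

\begin{defi}[Solutions]
A solution is a nonnegative classical solution of \eqref{F}. A Dirichlet solution in a smooth domain $\Omega$ is a solution which is continuous up to $\partial\Omega$ and vanishes there. A solution on a time interval $[a,b)$ is the restriction of a solution on some $(a-\eps,b)$.
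\end{defi}

No growth or integrability condition is imposed. Following \cite{WWW}, we consider the Morrey estimate
\begin{equation}\label{Morrey}
r^{m-2-n}\int_{t_0-2r^2}^{t_0-r^2}\int_{B_r(x_0)}\left(|\nabla u|^2+u^{p+1}+r^2|\partial_tu|^2\right)dxdt\leq M .
\end{equation}
The class $\mathcal F_M$ of \cite{WWW} consists of the ancient solutions which satisfy \eqref{Morrey} for all $x_0\in\R^n$, $t_0\leq0$ and $r>0$.

\subsection{Pseudolocality}
Our first result is named after Perelman's theorem for the Ricci flow \cite{P}.

\begin{thm}[Pseudolocality]\label{thm1}
For every $p>1$ there exists $\delta=\delta(n,p)>0$ with the following property. Let $u\in C(B_1\times[0,T))$ be a solution in $B_1\times(0,T)$ with $u(\cdot,0)\leq1$ in $B_1$. Then
\[u\leq2\quad\text{in }B_{1/2}\times[0,\min\{\delta,T\}).\]
\end{thm}

Nothing is assumed on the lateral boundary. As a consequence, Widder's uniqueness theorem for the heat equation \cite{W} extends to \eqref{F}.

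\begin{coro}[Uniqueness without growth conditions]\label{cor1}
Let $u_0\geq0$ be bounded and continuous on $\R^n$. Let $U$ be the usual $L^\infty$ solution with initial value $u_0$, and let $T_{\max}$ be its existence time. If $u\in C(\R^n\times[0,T))$ is any solution in $\R^n\times(0,T)$ with $u(\cdot,0)=u_0$, then $u=U$ for $t<\min\{T,T_{\max}\}$. In particular, $u_0\equiv0$ implies $u\equiv0$.
\end{coro}

\subsection{Applications: Blow-up analysis and blow-up times}
The energy estimate behind Theorem \ref{thm1} has two further consequences.

\begin{thm}[Local Morrey estimate]\label{thm2}
There are positive constants $T_0,r_0,C$, depending only on $n$ and $p$, such that every solution in $B_1\times(-1,0)$ satisfies \eqref{Morrey} for all $x_0\in B_{1/4}$, $t_0\in[-T_0/2,0]$ and $r\leq r_0$, with
\[M=C\left(1+\|u(\cdot,-T_0)\|_{H^1(B_{3/4})}^2\right).\]
\end{thm}

So for nonnegative classical solutions, the Morrey hypothesis in the results of \cite{WWW} on the end time singular set is automatically satisfied near each point.

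\begin{thm}[Universal bound on blow-up times]\label{thm3}
Let $p>p_S$ and let $\Omega$ be a smooth bounded convex domain, with first Dirichlet eigenvalue $\lambda_1$. There are constants $T_\ast$ and $C$, depending only on $\Omega$ and $p$, such that every Dirichlet solution in $\Omega\times(0,T)$ with $T>T_\ast$ extends to a global solution, and
\begin{equation}\label{decay}
\|u(\cdot,t)\|_{L^\infty(\Omega)}\leq Ce^{-\lambda_1t}\qquad\text{for all }t\geq T_\ast .
\end{equation}
\end{thm}

\begin{rmk}
\begin{enumerate}
\item In other words, a nonnegative solution either blows up by time $T_\ast$ or never does. For $p<p_S$ this is false, as one sees by starting slightly above a positive steady state.
\item The bound \eqref{decay} passes to the unbounded threshold solutions of Ni-Sacks-Tavantzis \cite{NST}, which are increasing limits of global classical solutions. Their eventual regularity and decay were proved in \cite{CDZ}, with constants depending on the initial value. Bounds independent of the initial value go back to Fila-Souplet-Weissler \cite{FSW}, for subcritical exponents.
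\end{enumerate}
\end{rmk}

\subsection{Universal Morrey estimate and a Liouville theorem}
For $p>5$, no information on the initial value is needed either.

\begin{thm}\label{thm4}
If $p>5$, every solution in $B_2\times(-4,4)$ satisfies
\[\int_{-1}^1\int_{B_1}\left(|\nabla u|^2+u^{p+1}+|\partial_tu|^2\right)dxdt\leq C(n,p).\]
Consequently there is $M=M(n,p)$ such that every solution in $\R^n\times(-\infty,0)$ belongs to $\mathcal F_M$.
\end{thm}

\begin{thm}[Liouville theorem]\label{thm5}
If $p>5$, the only Dirichlet solution in $\{x_n>0\}\times(-\infty,0)$ is $u\equiv0$.
\end{thm}

\begin{rmk}
\begin{enumerate}
\item For $n=3$ these two theorems cover all supercritical exponents. They make no assertion for $p_S\leq p\leq5$.
\item Theorem \ref{thm5} applies in particular to steady states. Positive Dirichlet solutions of $-\Delta u=u^p$ in a half-space were excluded by Gidas-Spruck \cite{GS2} for $p\leq p_S$. For larger $p$ they were excluded by Chen-Lin-Zou \cite{CLZ} if bounded, and by Dupaigne-Sirakov-Souplet \cite{DSS} if monotone or bounded on strips. See Li-Souplet \cite{LS} for a recent account. For $p>5$ we need none of these assumptions.
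\end{enumerate}
\end{rmk}

\subsection{Difficulties and approaches}
Define the energy density and the stress tensor by
\[e=\frac{|\nabla u|^2}2-\frac{u^{p+1}}{p+1},\qquad S=eI-\nabla u\otimes\nabla u .\]
For a compactly supported weight $\varphi$,
\[\frac d{dt}\int e\varphi=\int\left(e\,\partial_t\varphi-\varphi|\partial_tu|^2-S:\nabla^2\varphi\right).\]
The obstacle to a purely local estimate is the last term, because $\nabla^2\varphi$ is much larger than $\varphi$ near the edge of its support. However, the large part of $\nabla^2\varphi$ is a nonnegative matrix, so it would be harmless if $S\geq0$. This is how Brakke \cite{B} uses spheres as barriers. For the Allen-Cahn equation, $S\geq0$ is Modica's inequality \cite{Mo}, whose parabolic version is central in Ilmanen \cite{I}. See Ambrosio-Soner \cite{AS} for higher codimension, and \cite{WW} for the link between \eqref{F} and Brakke flows under an energy bound.

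For \eqref{F} the pointwise inequality $S\geq0$ is false. Our key result, Theorem \ref{thm stress}, says that it is true in an integral sense, up to terms which can be absorbed. To prove it, we slice the superlevel sets by lines of a given direction and dilate each resulting interval about its own midpoint. This is Brock's continuous Steiner symmetrization \cite{Br} followed by a stretching, and Lemma \ref{lem rearr} is an infinitesimal form of his P\'olya-Szeg\H o inequality. Its proof compares pairs of intervals, as in \cite{CHVY}. The error is governed by the lengths of the intervals. High superlevel sets have small volume, so these lengths are small for most directions. That is enough, since $S$ is a quadratic form in the direction.

Taking the trace gives a short proof of the subcritical Liouville theorems, see Remark \ref{rmk Quittner}. We claim no novelty for this by-product, whose method may overlap with the recent solution of the Lane-Emden conjecture \cite{O}. For $p>p_S$ the trace gives no information, and we need the full matrix inequality.

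Theorem \ref{thm4} uses the rank of $S$ rather than its sign. If $m<3$, the leading part of $S$ has rank at least $n-2$. Divergence-free matrix measures of this rank do not charge sets of dimension less than $n-2$, see \cite{ADHR}. We prove a quantitative version by the heat flow, a tool used for related questions by Stolyarov \cite{St}. It shows that large energy must be spread so thinly that $\eps$-regularity applies to a fixed fraction of it, which contradicts Kaplan's bounds.

Section \ref{sec pre} contains standard tools. Sections \ref{sec stress} and \ref{sec sphere} establish the positivity of $S$ and the barrier estimate. The main theorems are proved in Sections \ref{sec pseudo}--\ref{sec half}, and two lemmas which do not involve the equation are proved in the appendices.

\medskip
\textbf{Notation.}
\begin{itemize}
\item Unless stated otherwise, $C$ and $c$ are positive constants depending only on $n$ and $p$.
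\item $Q_r(x,t)=B_r(x)\times(t-r^2,t+r^2)$ and $Q_r=Q_r(0,0)$.
\item $G(x,t)$ is the heat kernel, $\rho=G(\cdot,1)$, and $P_\sigma$ is convolution in $x$ with $G(\cdot,\sigma)$.
\item $D=|\nabla u|^2+u^{p+1}$ and $W=u^{p+1}-|\nabla u|^2$.
\end{itemize}

\section{Preliminaries}\label{sec pre}

For a nonnegative $C^2$ function $u$, put $g=\Delta u+u^p$. Thus $g=\partial_tu$ for solutions. Direct computation gives
\begin{gather}
\dv S=-g\nabla u,\qquad W=ug-\tfrac12\Delta(u^2),\label{id1}\\
|\nabla u|^2=me+\alpha W,\qquad D=2me+(m-1)W.\label{id2}
\end{gather}
For a solution or a Dirichlet solution, and a weight $\varphi$ with compact spatial support,
\begin{equation}\label{id3}
\frac d{dt}\int e\varphi=\int\left(e\,\partial_t\varphi-\varphi|\partial_tu|^2-\partial_tu\nabla u\cdot\nabla\varphi\right).
\end{equation}
Taking $\varphi=\eta^2$ with compact support in space-time, we get
\begin{equation}\label{ut}
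\iint\eta^2|\partial_tu|^2\leq C\iint\left(|\nabla\eta|^2+|\eta\,\partial_t\eta|\right)D .
\end{equation}
We also recall Kaplan's bound: a solution in $Q_2$ satisfies
\begin{equation}\label{Kaplan}
\sup_{|t|<1}\int_{B_1}u(x,t)dx+\iint_{Q_1}u^p\leq C .
\end{equation}
Indeed, if $\theta$ is a high power of a cut-off function, then $y=\int u\theta$ satisfies $y'\geq\frac12\int u^p\theta-C\geq cy^p-C$. Since $y$ is finite for $t<4$, we have $y\leq C$ for $t\leq3$, and \eqref{Kaplan} follows by integration.

The next lemma is a standard consequence of the monotonicity formula \cite{GK,CDZ}. We include the proof because the form of the error term matters.

\begin{lem}\label{lem mono}
Let $u$ be a solution in $B_1\times[t_\ast,t_0)$, where $\tau_\ast:=t_0-t_\ast\leq1$, and let $x_0\in B_{1/4}$. Put
\begin{align*}
\beta={}&\tau_\ast^\alpha\int_{B_{1/2}}\left(\tau_\ast|\nabla u|^2+u^2\right)(x,t_\ast)\,G(x-x_0,\tau_\ast)dx\\
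&+\int_{t_\ast}^{t_0}\exp\Big(-\frac1{300(t_0-t)}\Big)\int_{B_{1/2}}(D+u^2)\,dxdt
\end{align*}
and $\bar\beta=\beta+\beta^{2/(p+1)}$. Then for $0<\tau\leq\tau_\ast$ and $0<r\leq\min\{\frac1{16},\frac12\sqrt{\tau_\ast}\}$,
\begin{gather}
\tau^\alpha\int_{B_{3/8}}u(x,t_0-\tau)^2G(x-x_0,\tau)dx\leq C\bar\beta,\label{mono1}\\
r^{m-2-n}\int_{t_0-4r^2}^{t_0-r^2/2}\int_{B_{2r}(x_0)}D\leq C\bar\beta.\label{mono2}
\end{gather}
For a Dirichlet solution in a smooth bounded convex domain $\Omega$, \eqref{mono1} holds for all $x_0\in\Omega$ and $\tau_\ast>0$, with the balls replaced by $\Omega$ and without the second term in $\beta$.
\end{lem}

\begin{proof}
Put $\tau=t_0-t$, $y=(x-x_0)/\sqrt\tau$, $s=-\log\tau$ and $w(y,s)=\tau^{\alpha/2}u(x,t)$. Then
\begin{equation}\label{ss}
\partial_sw=\rho^{-1}\dv(\rho\nabla w)-\tfrac\alpha2w+w^p .
\end{equation}
Fix a cut-off function $\theta(x)\in C_c^\infty(B_{1/2})$ equal to $1$ on $B_{3/8}$, regard it as a function of $(y,s)$, and set
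\begin{equation}\label{EH}
E=\int\Big(\frac{|\nabla w|^2}2+\frac\alpha4w^2-\frac{w^{p+1}}{p+1}\Big)\theta^2\rho,\qquad H=\int w^2\theta^2\rho .
\end{equation}
Testing \eqref{ss} with $\partial_sw\,\theta^2\rho$ and with $w\theta^2\rho$ gives
\begin{equation}\label{EH2}
E'\leq\mathcal R,\qquad \frac12H'\geq-2E+\frac{p-1}{p+1}\int w^{p+1}\theta^2\rho-\mathcal R .
\end{equation}
Here $\mathcal R$ is $C$ times the integral of $(|\nabla w|^2+w^2+w^{p+1})\rho$ over the support of $\nabla\theta$. On that set $|x-x_0|\geq\frac18$. Hence $\int\mathcal R\,ds\leq C\beta$, and $E\leq C\beta$ for all $s\geq s_\ast:=-\log\tau_\ast$.

By H\"older's inequality, $\widetilde H=H+2\int_{s_\ast}^s\mathcal R$ satisfies
\[\widetilde H'\geq c(\widetilde H-C\beta)_+^{(p+1)/2}-C\beta .\]
Since $\widetilde H$ is finite for all $s\geq s_\ast$, we must have $\widetilde H\leq C\bar\beta$. This is \eqref{mono1}. Integrating \eqref{EH2} and using $E\leq C\beta$ again, we obtain $\int_s^{s+3}\int(w^{p+1}+|\nabla w|^2)\theta^2\rho\leq C\bar\beta$, which gives \eqref{mono2}.

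In a convex domain take $\theta\equiv1$. Then \eqref{EH2} holds with $\mathcal R=0$, because the boundary term in $E'$ is $-\frac14\int|\nabla w|^2(y\cdot\nu)\rho\leq0$, see \cite{GK}.
\end{proof}

If $u\leq M$ in $B_R(x_0)\times[t_0-\tau,t_0]$, comparison with the heat equation gives
\begin{equation}\label{compare}
u(x_0,t_0)\leq e^{M^{p-1}\tau}\Big(\int_{B_R(x_0)}u(x,t_0-\tau)G(x-x_0,\tau)dx+CMe^{-cR^2/\tau}\Big).
\end{equation}
This also holds for Dirichlet solutions extended by zero.

\begin{lem}[$\eps$-regularity]\label{lem eps}
There is $\eps_1(n,p)>0$ with the following property. Let $u$ be a solution near $\overline{B_R}\times[t_1,t_2]$ such that
\[\tau^\alpha\int_{B_R}u(x,t_0-\tau)^2G(x-x_0,\tau)dx\leq\eps_1\]
whenever $x_0\in B_R$ and $t_1\leq t_0-\tau<t_0\leq t_2$. Then:
\begin{enumerate}
\item[(i)] $u\leq Cd^{-\alpha}$, where $d=\min\{R-|x|,\sqrt{t-t_1}\}$;
\item[(ii)] if also $u(\cdot,t_1)\leq R^{-\alpha}$, the same holds with $d=R-|x|$.
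\end{enumerate}
For a Dirichlet solution in a bounded domain $\Omega$, (i) holds with $B_R$ replaced by $\Omega$ and $d=\sqrt{t-t_1}$.
\end{lem}

\begin{proof}
Let $d^\alpha u$ attain a positive maximum at $(x_0,t_0)$. Write $u(x_0,t_0)=\lambda^{-\alpha}$ and $d(x_0,t_0)=2\Lambda\lambda$. We must bound $\Lambda$, so assume $\Lambda\geq1$. Put $\tau=\min\{\lambda^2,t_0-t_1\}$. In case (i) we have $\tau=\lambda^2$. In both cases $u\leq2^\alpha\lambda^{-\alpha}$ in $B_{\Lambda\lambda}(x_0)\times[t_0-\tau,t_0]$.

Apply \eqref{compare} in this cylinder. If $\tau=\lambda^2$, the integral is at most $\eps_1^{1/2}\lambda^{-\alpha}$. Otherwise it is at most $R^{-\alpha}\leq(2\Lambda\lambda)^{-\alpha}$. Hence
\[1\leq e^4\left(\eps_1^{1/2}+(2\Lambda)^{-\alpha}+Ce^{-c\Lambda^2}\right),\]
which bounds $\Lambda$ if $\eps_1$ is small.
\end{proof}

\begin{coro}\label{cor eps}
There is $\eps_0(n,p)>0$ such that a solution in $Q_1$ with $\iint_{Q_1}D\leq\eps_0$ satisfies $u\leq C$ in $Q_{1/8}$.
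\end{coro}

\begin{proof}
Choose $t_\ast\in(-\frac12,-\frac14)$ with $\int_{B_1}D(\cdot,t_\ast)\leq4\eps_0$. For $x_0\in B_{1/4}$ and $|t_0|\leq\frac1{16}$ we have $\beta\leq C\eps_0^{2/(p+1)}$. Now apply \eqref{mono1} and Lemma \ref{lem eps}(i) with $R=\frac14$.
\end{proof}

\section{Positivity of the stress tensor}\label{sec stress}

In this section there is no time variable. The set $\Omega$ is either $\R^n$ or a smooth bounded convex domain. Functions vanishing on $\partial\Omega$ are extended by zero, and volume integrals are taken over $\Omega$.

Let $w\in C^2(\overline\Omega)$ be nonnegative and vanish on $\partial\Omega$ and outside $B_1$.

\begin{defi}
Let $\omega\in\mathbb S^{n-1}$. If $x\in\Omega$ and $\partial_\omega w(x)\neq0$, let $\ell_\omega(x)$ be the length of the component of $\{s:w(x+s\omega)>w(x)\}$ which has $0$ as an endpoint. Otherwise let $\ell_\omega(x)=0$. Put
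\[\zeta_\omega=\tfrac12\,\ell_\omega\,|\partial_\omega w| .\]
\end{defi}

The function $\ell_\omega(x)$ is lower semicontinuous in $(x,\omega)$, and $\ell_\omega=\ell_{-\omega}\leq2$. On a line of direction $\omega$, let $\mathcal I(c)$ be the family of components of $\{w>c\}$. By Sard's lemma, almost every $c>0$ is a regular value of $w$ on the line. So the coarea formula gives, for bounded Borel functions $k$,
\begin{equation}\label{coarea}
\int k\,\zeta_\omega\,ds=\int_0^\infty\sum_{(a,b)\in\mathcal I(c)}\frac{b-a}2\big(k(a)+k(b)\big)\,dc .
\end{equation}
If $\partial_\omega w(x)>0$, the points $x+s\omega$ with $0<s<\ell_\omega(x)$ lie in $\{w>w(x)\}$. Polar coordinates centered at $x$ therefore give
\begin{equation}\label{polar}
\int_{\mathbb S^{n-1}}\ell_\omega(x)^n\,d\omega\leq2n\,|\{w>w(x)\}| .
\end{equation}

\begin{lem}\label{lem rearr}
For every $\omega\in\mathbb S^{n-1}$,
\[\int(-\Delta w)\,\zeta_\omega\leq\int\Big(\frac{|\nabla w|^2}2-|\partial_\omega w|^2\Big)+C\int_{\partial\Omega}|\nabla w|^2 .\]
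\end{lem}

This lemma is proved in Appendix \ref{appA}. We now use it to obtain the key inequality. Let $\eta=(1-|x|^2)_+^3$.

\begin{thm}\label{thm stress}
Let $u\in C^2(\overline\Omega\cap\overline{B_1})$ be nonnegative and vanish on $\partial\Omega$, and let $g=\Delta u+u^p$. For every unit vector $\xi$ and every $\eps\in(0,1)$,
\[\int\eta^2S(\xi,\xi)\geq-C\eps\int_{B_1}\left(|\nabla u|^2+g^2\right)-\frac C{\eps^{2n+3}}\int_{B_1}u^2-C\int_{\partial\Omega\cap B_1}|\nabla u|^2 .\]
\end{thm}

\begin{proof}
Denote the three integrals on the right by $N^2$, $Z^2$ and $\Gamma^2$. We may assume $Z>0$. The function $w=\eta u$ satisfies
\[-\Delta w=\eta u^p+h,\qquad h=-\eta g-2\nabla\eta\cdot\nabla u-u\Delta\eta,\]
and $\|h\|_2+\|\nabla w\|_2\leq C(N+Z)$.

\textbf{Step 1. One direction.} In $B_1$ we have $\eta u^p=\eta^{1-p}w^p$, and $\eta^{1-p}$ is convex. The trapezoidal rule overestimates the integral of a convex function, so \eqref{coarea} gives
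\[\int\eta u^p\zeta_\omega\geq\int_0^\infty c^p\int_{\{w>c\}}\eta^{1-p}\,dxdc=\int\eta^2\frac{u^{p+1}}{p+1}.\]
Together with Lemma \ref{lem rearr}, this shows
\begin{equation}\label{onedir}
\int\Big(\frac{|\nabla w|^2}2-|\partial_\omega w|^2-\eta^2\frac{u^{p+1}}{p+1}\Big)\geq-\eps\|h\|_2^2-\eps^{-1}\|\zeta_\omega\|_2^2-C\Gamma^2 .
\end{equation}

\textbf{Step 2. Choice of the direction.} Let $M=\eps^{-n}Z$, so that $|\{w>M\}|\leq\eps^{2n}$. The cap $\Sigma=\{\omega:|\omega-\xi|<\eps\}$ has measure at least $c\eps^{n-1}$. If $w(x)\geq M$, then by \eqref{polar} and H\"older's inequality the mean value of $\ell_\omega(x)^2$ over $\Sigma$ is at most $C\eps^2$.

For the lower levels, note that $\partial\Omega\cap B_1$ has area at most $C$ by convexity. Hence $\int\eta u^p=-\int\Delta w-\int h\leq C(N+Z+\Gamma)$, and
\[\int_{\{w<M\}}|\nabla w|^2=\int\min\{w,M\}(\eta u^p+h)\leq CM(N+Z+\Gamma).\]
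Averaging over $\Sigma$, we find $\omega\in\Sigma$ such that
\begin{align*}
\eps^{-1}\|\zeta_\omega\|_2^2&\leq C\eps(N+Z)^2+C\eps^{-n-1}Z(N+Z+\Gamma)\\
&\leq C\eps(N^2+\Gamma^2)+C\eps^{-2n-3}Z^2 .
\end{align*}
Use this $\omega$ in \eqref{onedir}. On the left, replacing $\omega$ by $\xi$ costs at most $C\eps(N+Z)^2$, and replacing $\nabla w$ by $\eta\nabla u$ costs at most $CZ(N+Z)$. The theorem follows.
\end{proof}

The sign of $u$ is essential here. A periodic solution $u(x_1)$ of $u''+|u|^{p-1}u=0$ with amplitude $a$ has $S_{11}\equiv-a^{p+1}/(p+1)$, which violates the inequality for small $\eps$ and large $a$.

Next we pass to weights which degenerate. Fix
\[K=(2n+7)m .\]
Then $K-(4n+14)=2K/(p+1)$, so Young's inequality gives
\begin{equation}\label{Young}
\psi^{K-j}u^2\leq\delta\psi^Ku^{p+1}+C(\delta,L)\qquad\text{if }0\leq\psi\leq L,\quad 0\leq j\leq4n+14 .
\end{equation}

\begin{prop}\label{prop weighted}
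Let $\psi\geq0$ be a function and $A\geq0$ a symmetric matrix field on $\R^n$. Assume both are bounded by $L$ and $L$-Lipschitz, and $\Omega\cap\{\psi>0\}\subset B_L$. Let $u\geq0$ be $C^2$ on the closure of this set and vanish on $\partial\Omega$. Then for every $\delta>0$,
\[\int\psi^{K-2}S:A\geq-\delta\int\psi^K(D+g^2)-\delta\int_{\partial\Omega}\psi^K|\nabla u|^2-C(n,p,L,\delta).\]
\end{prop}

\begin{proof}
Constants may depend on $L$, and we may assume that $\delta$ is small. Where $\psi(y)>0$, put
\[r(y)=\delta\psi(y)^3,\qquad k(x,y)=\|\eta\|_{L^2(\R^n)}^{-2}\,r(y)^{-n}\,\eta\Big(\frac{x-y}{r(y)}\Big)^2 .\]
If $|x-y|\leq\max\{r(x),r(y)\}$, then $\psi(y)/\psi(x)$ and $r(y)/r(x)$ both equal $1+O(\delta\psi(x)^2)$, and $|A(y)-A(x)|\leq C\delta\psi(x)^2$. Comparing $k$ with the kernel in which $r(y)$ is replaced by $r(x)$, we obtain
\begin{equation}\label{partition}
\int_{\{\psi>0\}} k(x,y)\psi(y)^{K-2}A(y)\,dy=\psi(x)^{K-2}A(x)+O\big(\delta\psi(x)^K\big),
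\end{equation}
where $y$ is not restricted to $\Omega$.

Theorem \ref{thm stress}, scaled to $B=B_r(y)$ with $r=r(y)$ and applied to the eigenvectors of $A(y)$, gives
\begin{align*}
&\int k(x,y)S(x):A(y)\,dx\\
&\quad\geq-\frac C{r^n}\Big(\eps\int_B(|\nabla u|^2+r^2g^2)+\frac1{\eps^{2n+3}r^2}\int_Bu^2+r\int_{\partial\Omega\cap B}|\nabla u|^2\Big).
\end{align*}
Take $\eps=\delta\psi(y)^2$, multiply by $\psi(y)^{K-2}$ and integrate in $y$. By Fubini's theorem, \eqref{partition} and $|S|\leq CD$,
\[\int\psi^{K-2}S:A\geq-C\delta\int\psi^K(D+g^2)-C\delta\int_{\partial\Omega}\psi^K|\nabla u|^2-C_\delta\int\psi^{K-4n-14}u^2 .\]
It remains to apply \eqref{Young} and rename $\delta$.
\end{proof}

\begin{rmk}\label{rmk Quittner}
Let $p<p_S$ and let $u$ be a solution in $Q_2$. Take $A=I$ and $\psi=(1-|x|^2-t^2)_+$, and integrate in $t$. We have $\tr S=(\frac nm-1)|\nabla u|^2-\frac{n\alpha}mW$ with $n<m$, and $|\iint\psi^{K-2}W|\leq C\iint\psi^{K-4}u^2$. So \eqref{ut} and \eqref{Young} give $\iint\psi^{K-2}D\leq C$.

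For a solution on $\R^n\times\R$, scaling yields $\iint_{Q_R}(R^{-2}D+|\partial_tu|^2)\leq CR^{n-m}$, which tends to $0$. Thus $u$ is independent of $t$, and then $u\equiv0$. This recovers the Liouville theorems of \cite{GS1,Q}.
\end{rmk}

\section{Shrinking spheres as barriers}\label{sec sphere}

For $R>0$ let
\[\psi^\pm(x,t)=\Big(\pm\big(|x|^2+2(n-m)t-R^2\big)\Big)_+ .\]

\begin{prop}\label{prop sphere}
Let $R,T\leq L$. Assume one of the following:
\begin{enumerate}
\item[(I)] $\psi=\psi^-$, $\Omega=\R^n$, and $u$ is a solution near $\operatorname{spt}\psi\cap\{0\leq t<T\}$;
\item[(II)] $\psi=\psi^+$, $\Omega$ is a smooth convex domain with $0\in\Omega\subset B_R$, and $u$ is a Dirichlet solution in $\Omega\times[0,T)$.
\end{enumerate}
Then, with $C=C(n,p,L,\Omega)$,
\[\int_0^T\int_\Omega(T-t)^K\psi^KD\,dxdt\leq C+C\int_\Omega\left(\psi^K|\nabla u|^2\right)(x,0)\,dx .\]
In case (II) the last integral is zero.
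\end{prop}

\begin{proof}
By monotone convergence we may assume that $u$ is a solution up to and including time $T$. Put $\varphi=\psi^K$ and $Y(t)=\int e\varphi$.

\textbf{Step 1. An upper bound for $Y$.} On $\partial\Omega$ we have $S\nu=-\frac12|\nabla u|^2\nu$. Hence \eqref{id1} gives
\[\int\partial_tu\nabla u\cdot\nabla\varphi=\int S:\nabla^2\varphi+\frac12\int_{\partial\Omega}|\nabla u|^2\partial_\nu\varphi .\]
Moreover,
\[\partial_t\varphi=\pm2(n-m)K\psi^{K-1},\qquad\nabla^2\varphi=\pm2K\psi^{K-1}I+4K(K-1)\psi^{K-2}x\otimes x,\]
and $(n-m)e-\tr S=\alpha W$ by \eqref{id2}. So \eqref{id3} becomes
\begin{equation}\label{Yprime}
\begin{aligned}
Y'+\int\varphi|\partial_tu|^2&+K\int_{\partial\Omega}\psi^{K-1}(x\cdot\nu)|\nabla u|^2\\
&=\pm2K\alpha\int\psi^{K-1}W-4K(K-1)\int\psi^{K-2}S(x,x).
\end{aligned}
\end{equation}
The boundary term occurs only in case (II), where $x\cdot\nu\geq\operatorname{dist}(0,\partial\Omega)>0$.

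For $j\in\{K-1,K\}$ and $\delta>0$, \eqref{id1} and \eqref{Young} give
\begin{equation}\label{Wsmall}
\Big|\int\psi^jW\Big|\leq\int\psi^ju|\partial_tu|+C\int\psi^{j-2}u^2\leq\delta\int\varphi\left(D+|\partial_tu|^2\right)+C_\delta .
\end{equation}
To the last term of \eqref{Yprime} we apply Proposition \ref{prop weighted} with $A=x\otimes x$, after modifying $\psi$ and $A$ outside a large ball. For small $\delta$ its boundary error is absorbed on the left, and we obtain
\[Y'+\int\varphi|\partial_tu|^2\leq\frac1{4m}\int\varphi\left(D+|\partial_tu|^2\right)+C .\]
On the other hand, \eqref{id2} and \eqref{Wsmall} give $\int\varphi D\leq4mY+\int\varphi|\partial_tu|^2+C$. Therefore $Y'\leq Y+C$, and
\begin{equation}\label{Ybound}
Y(t)\leq C+C\,Y(0)_+\qquad\text{for }0\leq t\leq T .
\end{equation}

\textbf{Step 2. The space-time bound.} Let $\Psi=(T-t)\psi$. Since $W=\frac12(\partial_t-\Delta)(u^2)$, we can integrate by parts, and the term at $t=0$ is nonpositive. With \eqref{Young} this gives
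\[\iint\Psi^KW\leq C\iint\Psi^{K-2}u^2\leq\frac1{2m}\iint\Psi^KD+C .\]
By \eqref{id2},
\[\iint\Psi^KD\leq2m\int_0^T(T-t)^KY(t)\,dt+\frac12\iint\Psi^KD+C .\]
The proposition now follows from \eqref{Ybound}.
\end{proof}

\section{Proof of Theorems \ref{thm1} and \ref{thm2}}\label{sec pseudo}

Let $T_0=\frac1{16(n+m)}$ and $R=\frac34$. For $0\leq t\leq T_0$, the function $\psi^-$ is supported in $\{|x|^2\leq\frac{11}{16}\}$ and is at least $\frac3{16}$ on $B_{1/2}$. So Proposition \ref{prop sphere} shows that any solution in $B_1\times[0,T)$ with $T\leq T_0$ satisfies
\[\int_0^T\int_{B_{1/2}}(T-t)^K(D+u^2)\leq C+C\int_{B_{3/4}}|\nabla u(x,0)|^2dx .\]
For $0\leq t<t_0\leq T$ we have $\exp(-\frac1{300(t_0-t)})\leq Ct_0(T-t)^K$. Hence the quantity $\beta$ of Lemma \ref{lem mono}, with $t_\ast=0$, obeys
\begin{equation}\label{betabound}
\begin{aligned}
\beta\leq{}& t_0^\alpha\int_{B_{1/2}}\left(|\nabla u|^2+u^2\right)(x,0)\,G(x-x_0,t_0)dx\\
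&+Ct_0\Big(1+\int_{B_{3/4}}|\nabla u(x,0)|^2dx\Big).
\end{aligned}
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm2}]
Translate time so that $-T_0$ becomes $0$, and take $T=T_0$. For $t_0\in[T_0/2,T_0]$, \eqref{betabound} gives $\bar\beta\leq C(1+\|u(\cdot,0)\|^2_{H^1(B_{3/4})})$. Now \eqref{Morrey} follows from \eqref{mono2} and \eqref{ut}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
\textbf{Step 1. Initial values bounded in $C^1$.} We claim that there is $\delta_1(n,p)>0$ such that any solution in $B_1\times[0,T)$, with $T\leq\delta_1$ and $u+|\nabla u|\leq1$ at $t=0$, satisfies
\[u\leq C\quad\text{in }B_{1/8}\times[0,T).\]
Indeed, \eqref{betabound} gives $\beta\leq\delta_1^\alpha+C\delta_1$ for all $x_0\in B_{1/4}$ and $t_0\leq T$. For small $\delta_1$, \eqref{mono1} allows us to apply Lemma \ref{lem eps}(ii) with $R=\frac14$.

\textbf{Step 2. Bounded initial values.} Let $u$ be as in the theorem, let $\delta<4^{-m}$, and put
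\[\mathcal D=\left\{(x,t):\ 0\leq t<\min\{\delta,T\},\ |x|\leq\tfrac34-t^{1/m}\right\}.\]
It is enough to show that $u<2$ in $\mathcal D$. If this fails, there is a first time $t_1>0$ at which $u(x_1,t_1)=2$ for some $(x_1,t_1)\in\mathcal D$.

Put $c_1=1-2^{-1/m}$ and $r=t_1^{1/m}$. Since $m>2$, the ratio $r^2/t_1$ is a negative power of $t_1$, so it is large when $\delta$ is small. The cylinder $B_{c_1r}(x_1)\times[0,t_1/2]$ lies in $\mathcal D$, so $u\leq2$ there. Interior estimates give
\[|\nabla u(\cdot,t_1/2)|\leq Ct_1^{-1/2}=Cr^{-1-\alpha}\quad\text{in }B_{c_1r/2}(x_1).\]
Let $\lambda=c_2r$ with $c_2(n,p)$ small. Then $\lambda^\alpha u(x_1+\lambda x,\frac{t_1}2+\lambda^2t)$ satisfies the hypotheses of Step 1 with $T=t_1/(2\lambda^2)$, provided $\delta$ is small. Consequently
\[u\leq Cr^{-\alpha}\quad\text{in }B_{\lambda/8}(x_1)\times[0,t_1].\]
Now \eqref{compare}, with $\tau=t_1$, gives
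\[2=u(x_1,t_1)\leq e^{Ct_1/r^2}\left(1+Cr^{-\alpha}e^{-cr^2/t_1}\right).\]
The right side tends to $1$ as $t_1\to0$. This is a contradiction for small $\delta$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor1}]
Suppose $u=U$ on $[0,s]$, where $0\leq s<\min\{T,T_{\max}\}$. Choose $r>0$ with $U(\cdot,s)\leq r^{-\alpha}$. Theorem \ref{thm1}, applied in every ball of radius $r$, shows that $u\leq2r^{-\alpha}$ on $\R^n$ for $s\leq t<\min\{s+\delta r^2,T\}$. Bounded solutions are unique, so $u=U$ for a short time after $s$. The set of such $s$ is also closed by continuity, and the result follows.
\end{proof}

\section{Proof of Theorem \ref{thm3}}

Here constants depend on $\Omega$ and $p$. We may assume that $0\in\Omega\subset B_R$ and that $T$ is the maximal existence time. After a time shift by $1$, $u$ is a Dirichlet solution on $[0,T)$. Since $n>m$, we can put
\[T_1=\frac{R^2}{2(n-m)}+3 .\]
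Assume $T>T_1$. For $t\geq T_1-2$ we have $\psi^+\geq2(n-m)$ on all of $\Omega$. By case (II) of Proposition \ref{prop sphere} on $[0,T_1)$, there is $t_\ast\in(T_1-2,T_1-1)$ with
\[\int_\Omega(D+u^2)(x,t_\ast)\,dx\leq C .\]
For $x_0\in\Omega$ and $T_1\leq t_0<T$, the Dirichlet version of Lemma \ref{lem mono} therefore applies with
\[\beta\leq C(t_0-t_\ast)^{\frac{m-n}2}.\]
Hence there is $T_2=T_2(\Omega,p)>T_1$ such that the right side of \eqref{mono1} is at most $\eps_1$ whenever $t_0\geq T_2$. If $T>T_2$, Lemma \ref{lem eps} gives
\[\|u(\cdot,t)\|_\infty\leq C(t-T_2)^{-\frac1{p-1}}\qquad\text{for }T_2<t<T .\]
Thus $T=\infty$, and $\|u(\cdot,t)\|_\infty^{p-1}\leq\lambda_1/2$ after a time depending only on $\Omega$ and $p$. From that time on, comparison with the linear equation gives $\|u(\cdot,t)\|_\infty\leq Ce^{-\lambda_1t/2}$. The potential $\|u\|_\infty^{p-1}$ is then integrable in time, and a second comparison gives \eqref{decay}.\qed

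\section{Proof of Theorem \ref{thm4}}

From now on $p>5$, so $2<m<3$ and $\alpha<\frac12$. We need the following lemma, which is proved in Appendix \ref{appB}.

\begin{lem}\label{lem entropy}
Let $0<\gamma<1$ and $0<r<\frac12$. Let $B\geq0$ be a continuous, compactly supported symmetric matrix field on $\R^n$. Put $\mu=\tr B$ and
\[F=\int_{r^2}^1\frac{1+|\log\sigma|}{\sqrt\sigma}\,\Big\|\dv P_\sigma\Big(\frac\mu mI-B\Big)\Big\|_{L^1(\R^n)}d\sigma .\]
Divide $\R^n$ into cubes $q$ of side $r$, and call $q$ light if $\int_q\mu\leq r^{n-2-\gamma}\int\mu$. Then, with $C=C(n,m,\gamma)$,
\[\int\mu\leq C\sum_{q\ \mathrm{light}}\int_q\mu+\frac C{|\log r|}\Big(\int\mu+F\Big).\]
\end{lem}

\begin{prop}\label{prop main}
Let $u$ be a solution near $\overline{Q_4}$, and put
\[\Theta=\iint_{Q_4}D,\qquad a=\iint_{Q_2}u^p,\qquad b=\|u\|_{L^2(Q_2)}\left(\Theta^{1/2}+\|u\|_{L^2(Q_2)}\right).\]
There is $r_1(n,p)>0$ such that, if $0<r\leq r_1$ and $r^{3\alpha/2}\Theta\leq1$, then
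\[\iint_{Q_1}D\leq\frac{C\Theta}{|\log r|}+C|\log r|\left(r^{-\alpha}a+b\right).\]
\end{prop}

\begin{proof}
Norms in this proof are taken in space-time. Let $\chi\in C_c^\infty(Q_{3/2})$ be a cut-off function equal to $1$ on $Q_1$. Put
\[v=\chi u,\qquad B=\chi^2\nabla u\otimes\nabla u,\qquad\mu=\tr B .\]
By \eqref{ut}, $\iint_{Q_2}|\partial_tu|^2\leq C\Theta$. So \eqref{F} and \eqref{id1} give
\begin{equation}\label{vf}
-\Delta v=\chi u^p+h,\qquad\chi^2W=f-\tfrac12\Delta(v^2),\qquad\|v\|_2\|h\|_2+\|f\|_1\leq Cb,
\end{equation}
where $h=-\chi\partial_tu-2\nabla\chi\cdot\nabla u-u\Delta\chi$ and $f=\chi^2u\partial_tu+\nabla(\chi^2)\cdot\nabla(u^2)+\frac12u^2\Delta(\chi^2)$.

\textbf{Step 1. The divergence of $\frac\mu mI-B$.} Let $0<\sigma\leq1$ and $X(\sigma)=\sigma^{-\alpha/2}a+b$. The scaled form of \eqref{Kaplan} gives $\int_{B_s(x)}v(\cdot,t)\leq Cs^{n-\alpha}$ for all $x$, $t$ and $s\leq1$. Hence $P_\sigma v\leq C\sigma^{-\alpha/2}$, and by \eqref{vf},
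\[\|\nabla P_\sigma v\|_2^2\leq\|P_\sigma v\,\Delta P_\sigma v\|_1\leq CX(\sigma).\]
In particular $\|\Delta((P_\sigma v)^2)\|_1\leq CX(\sigma)$. The function $V_\sigma=P_\sigma(v^2)-(P_\sigma v)^2$ is nonnegative, so
\[\|V_\sigma\|_1=\|v\|_2^2-\|P_\sigma v\|_2^2=2\int_0^\sigma\|\nabla P_sv\|_2^2\,ds\leq C\sigma X(\sigma).\]
Since $\Delta P_{2\sigma}(v^2)=P_\sigma\Delta((P_\sigma v)^2)+\Delta P_\sigma V_\sigma$, it follows that $\|P_\sigma(\chi^2W)\|_1\leq CX(\sigma)$.

By \eqref{id2}, $\frac\mu mI-B=\chi^2S+\frac\alpha m\chi^2WI$. By \eqref{id1}, $\|\dv(\chi^2S)\|_1\leq C\Theta$. Therefore
\begin{equation}\label{divest}
\Big\|\dv P_\sigma\Big(\frac\mu mI-B\Big)\Big\|_1\leq C\Theta+C\sigma^{-1/2}X(\sigma).
\end{equation}

\textbf{Step 2. Reduction to light cells.} Divide the time axis into intervals $I_j$ of length $r^2$, and put $M_j=\int_{I_j}\int\mu$. Apply Lemma \ref{lem entropy} with $\gamma=\alpha/8$ to each field $\int_{I_j}B\,dt$, and sum over $j$. By \eqref{divest},
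\begin{equation}\label{lightsum}
\|\mu\|_1\leq C\sum_{\mathcal C\ \mathrm{light}}\iint_{\mathcal C}\mu+\frac{C\Theta}{|\log r|}+C|\log r|\left(r^{-\alpha}a+b\right).
\end{equation}
The sum runs over the cells $\mathcal C=q\times I_j$ with $0<\iint_{\mathcal C}\mu\leq r^{n-2-\gamma}M_j$. For such a cell, with center $z$, let $\mathcal C^\ast=Q_{8\sqrt nr}(z)$. If $r_1$ is small, these cylinders lie in $Q_2$. They have bounded overlap.

\textbf{Step 3. The energy of the light cells.} We distinguish three types.

First consider the cells with $M_j>r^{2-\gamma}\Theta$. Since $\sum M_j\leq\Theta$, the corresponding intervals have total length at most $r^\gamma$. By \eqref{id3}, $|\int\chi^2e\,dx|\leq C\Theta$ for every $t$. Also $\int\mu\,dx=m\int\chi^2e\,dx+\alpha\int f\,dx$. So these cells contribute at most $Cr^\gamma\Theta+Cb$.

Second, the cells with $\iint_{\mathcal C}\mu\leq r^\gamma\iint_{\mathcal C^\ast}D$ contribute at most $Cr^\gamma\Theta$.

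Each remaining light cell satisfies $\iint_{\mathcal C^\ast}D\leq r^{n-3\gamma}\Theta$, and thus
\[r^{m-2-n}\iint_{\mathcal C^\ast}D\leq r^{2\alpha-3\gamma}\Theta\leq r^{\alpha/8}.\]
If $r_1$ is small, Corollary \ref{cor eps} gives $v\leq u\leq M:=Cr^{-\alpha}$ on $\mathcal C$. We have $\mu\leq2|\nabla v|^2+2u^2|\nabla\chi|^2$, and by \eqref{vf},
\[\iint_{\{v\leq M\}}|\nabla v|^2=\iint\min\{v,M\}(\chi u^p+h)\leq Ma+Cb .\]
So these cells contribute at most $C(r^{-\alpha}a+b)$.

Insert the three bounds into \eqref{lightsum}. Since $\iint\chi^2D=2\|\mu\|_1+\iint f$, the proposition follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm4}]
In Proposition \ref{prop main} we have $a\leq C$ and $b\leq C(1+\Theta^{1/2})$, by \eqref{Kaplan}. If $\Theta$ is large, the choice $r=\Theta^{-2/(3\alpha)}$ gives $\iint_{Q_1}D\leq C\Theta/\log\Theta$. After scaling, we find that for every $\eps>0$,
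\begin{equation}\label{absorb}
\iint_{Q_s(z)}D\leq\eps\iint_{Q_{4s}(z)}D+C_\eps s^{n+2-m}
\end{equation}
whenever $u$ is a solution near $\overline{Q_{4s}(z)}$.

We conclude by Simon's absorption argument \cite{Si}. For a solution in $Q_2$, the quantity
\[\mathcal N=\sup\Big\{s^{m-2-n}\iint_{Q_{s/2}(z)}D:\ Q_s(z)\subset Q_{7/4}\Big\}\]
is finite. Cover $Q_{s/2}(z)$ by $C(n)$ cylinders $Q_{s/32}(z_i)$ with $z_i\in Q_{s/2}(z)$. Since $Q_{s/4}(z_i)\subset Q_s(z)$, \eqref{absorb} gives $\mathcal N\leq C\eps\mathcal N+C_\eps$. Hence $\mathcal N\leq C$ and $\iint_{Q_{3/2}}D\leq C$. The bound for $\partial_tu$ follows from \eqref{ut}. The assertion on ancient solutions follows by scaling and covering.
\end{proof}

For the next section we need a homogeneous form of this estimate.

\begin{coro}\label{cor linear}
Every solution in $Q_1$ satisfies
\[\iint_{Q_{1/2}}D\leq CJ^2,\qquad\text{where }J=\int_{B_{7/8}}u(x,\tfrac78)\,dx .\]
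\end{coro}

\begin{proof}
By Theorem \ref{thm4} we may assume that $J$ is small. Let $\phi>0$ be the first Dirichlet eigenfunction of $B_{7/8}$. Then $y=\int u\phi$ satisfies $y'+Cy\geq\int u^p\phi$, so
\[\iint_{Q_{3/4}}(u+u^p)\leq CJ .\]
For $z\in Q_{5/8}$, rescale $Q_{1/8}(z)$ to $Q_4$ and apply Proposition \ref{prop main}. Here $\Theta\leq C$ by Theorem \ref{thm4}, while $a$ and $b$ tend to zero with $J$. Choosing first $r$ and then $J$ small, we can apply Corollary \ref{cor eps}. Thus $u\leq C$ in $Q_{5/8}$.

Now \eqref{F} is a linear equation with bounded potential in $Q_{5/8}$. Hence $u+|\nabla u|\leq C\|u\|_{L^1(Q_{5/8})}\leq CJ$ in $Q_{1/2}$.
\end{proof}

\section{Proof of Theorem \ref{thm5}}\label{sec half}

Write $Q_r^+(z)=Q_r(z)\cap\{x_n>0\}$.

\textbf{Step 1. The estimate up to the boundary.} After a scaling and a translation, consider a Dirichlet solution in the half-space which is defined for $|t|\leq16$. Put $\Theta=\iint_{Q_4^+}D$. Test the identity $\dv S=-\partial_tu\nabla u$ with a cut-off function times the $n$-th coordinate vector. Together with \eqref{ut}, this gives
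\begin{equation}\label{Rellich}
\iint_{Q_2\cap\{x_n=0\}}|\partial_nu|^2\leq C\Theta .
\end{equation}
Let $z=(x,t)$, where $x=(x',d)$ and $d$ is small, and put
\[\Sigma_z=\{(y',0,t'):\ |y'-x'|<d,\ d^2<t'-t<2d^2\}.\]
Since $u$ is a nonnegative supersolution of the heat equation, it dominates the Dirichlet heat potential of its earlier values. The explicit heat kernel of the half-space gives
\[\partial_nu\geq cd^{-n-1}\int_{B_{7d/8}(x)}u(\cdot,t+\tfrac78d^2)\qquad\text{on }\Sigma_z .\]
By Corollary \ref{cor linear}, scaled to $Q_d(z)$,
\[\iint_{Q_{d/2}(z)}D\leq Cd^{n+2}\inf_{\Sigma_z}|\partial_nu|^2\leq Cd\iint_{\Sigma_z}|\partial_nu|^2 .\]
The layer $Q_1^+\cap\{\frac23d\leq x_n\leq\frac43d\}$ can be covered by such cylinders so that the sets $\Sigma_z$ lie in $Q_2$ and have bounded overlap. Summing over dyadic $d$ and using \eqref{Rellich}, we obtain for small $h$
\begin{equation}\label{layer}
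\iint_{Q_1^+\cap\{x_n<h\}}D\leq Ch\Theta .
\end{equation}
By Theorem \ref{thm4}, the integral over $Q_1^+\cap\{x_n\geq h\}$ is at most $C(h)$. So \eqref{absorb} holds for half-cylinders centered on the boundary.

We repeat the absorption argument for these half-cylinders. In the covering, the part away from the boundary is estimated directly by Theorem \ref{thm4}. For the ancient solution $u$, we conclude with \eqref{ut} that
\begin{equation}\label{halfMorrey}
\iint_{Q_r^+(x,t)}\left(D+r^2|\partial_tu|^2\right)\leq Cr^{n+2-m}\qquad\text{if }x_n\geq0,\ t\leq-4r^2 .
\end{equation}

\textbf{Step 2. Self-similar variables.} Define $w$ as in the proof of Lemma \ref{lem mono}, with base point $(0,0)$. It solves \eqref{ss} in $\{y_n>0\}\times\R$ and vanishes on $\{y_n=0\}$. By \eqref{halfMorrey} and \eqref{layer}, for all $s\in\R$ and small $h$,
\begin{gather}
\int_s^{s+1}\!\!\int\left(|\nabla w|^2+w^2+w^{p+1}+|\partial_sw|^2\right)(1+|y|^2)\rho\leq C,\label{wbound}\\
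\int_s^{s+1}\!\!\int_{\{y_n<h\}}\left(|\nabla w|^2+w^2\right)\rho\leq Ch .\label{wlayer}
\end{gather}
The bound \eqref{wbound} justifies the integrations by parts below, as identities between distributions in $s$. Define $E$ and $H$ by \eqref{EH} with $\theta\equiv1$. Then
\begin{equation}\label{EH3}
E'=-\int|\partial_sw|^2\rho,\qquad\frac12H'=-2E+\frac{p-1}{p+1}\int w^{p+1}\rho .
\end{equation}
The monotone function $E$ is bounded by \eqref{wbound}. Hence $\int_\R\int|\partial_sw|^2\rho<\infty$.

\textbf{Step 3. A Pohozaev identity.} In the spirit of \cite{GK}, we test \eqref{ss} with $-2\partial_nw\,\rho$ and with $y_nw\rho$. This gives
\begin{align*}
-2\int\partial_sw\,\partial_nw\,\rho&=\int_{\{y_n=0\}}|\partial_nw|^2\rho+\int\Big(\frac{|\nabla w|^2}2+\frac\alpha4w^2-\frac{w^{p+1}}{p+1}\Big)y_n\rho,\\
\int\partial_sw\,w\,y_n\rho&=-\int\Big(|\nabla w|^2+\frac{2\alpha+1}4w^2-w^{p+1}\Big)y_n\rho .
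\end{align*}
Add $\frac1{p+1}$ times the second identity to the first, and drop the boundary term:
\[\int\Big(\frac{|\nabla w|^2}m+\frac{w^2}{4(p+1)}\Big)y_n\rho\leq\int\partial_sw\Big(\frac{y_nw}{p+1}-2\partial_nw\Big)\rho .\]
By Step 2, the integral of the right side over $(s,s+1)$ tends to $0$ as $s\to-\infty$. Together with \eqref{wlayer}, this shows
\[\lim_{s\to-\infty}\int_s^{s+1}\!\!\int\left(|\nabla w|^2+w^2\right)\rho=0 .\]
Since $E$ is nonincreasing, $E\leq0$ on $\R$. Then \eqref{EH3} gives $H'\geq cH^{(p+1)/2}$ on $\R$, which forces $H\equiv0$. Thus $u\equiv0$.\qed

\appendix

\section{Proof of Lemma \ref{lem rearr}}\label{appA}

We may take $\omega$ to be the first coordinate direction, and we omit it from the notation.

\textbf{Step 1. Transverse derivatives.} Let $v,\tilde v$ be the restrictions of $w$ to two lines of direction $\omega$, both parametrized by $x_1$. Let $\zeta,\tilde\zeta$ and $\mathcal I,\tilde{\mathcal I}$ be the corresponding objects. By \eqref{coarea},
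\[\int v\zeta=\frac12\int v^2,\qquad\int\tilde v\tilde\zeta=\frac12\int\tilde v^2 .\]
For each point $a$ we have $\tilde v(a)=\int_0^\infty\sum_{J\in\tilde{\mathcal I}(\tilde c)}\mathbf 1_{\bar J}(a)\,d\tilde c$, and similarly for $v$. So \eqref{coarea} also gives
\[\int(\tilde v\zeta+v\tilde\zeta)=\iint\sum_{I\in\mathcal I(c)}\sum_{J\in\tilde{\mathcal I}(\tilde c)}\Big(\frac{|I|}2\,\#(\partial I\cap\bar J)+\frac{|J|}2\,\#(\partial J\cap\bar I)\Big)dc\,d\tilde c .\]
If $I\cap J\neq\emptyset$, each of its two endpoints is an endpoint of one interval lying in the closure of the other. Hence each summand is at least $|I\cap J|$, and the right side is at least $\int v\tilde v$. It follows that
\[\int(v-\tilde v)(\zeta-\tilde\zeta)\leq\frac12\int(v-\tilde v)^2 .\]
Let $\mathbf e_j$ be a coordinate vector with $j\geq2$. Apply this to lines which differ by $h\mathbf e_j$, and integrate over all lines:
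\[\int\frac{2w(x)-w(x+h\mathbf e_j)-w(x-h\mathbf e_j)}{h^2}\,\zeta(x)\,dx\leq\frac12\int|\partial_jw|^2 .\]
At distance more than $h$ from $\partial\Omega$, the quotient is bounded and converges to $-\partial_j^2w$. In the remaining layer of $\Omega$, it is at most $2h^{-1}|\nabla w(x)|+O(1)$ in absolute value, while $\zeta\leq|\nabla w|$. Letting $h\to0$, we get
\begin{equation}\label{transverse}
\int(-\partial_j^2w)\,\zeta\leq\frac12\int|\partial_jw|^2+2\int_{\partial\Omega}|\nabla w|^2 .
\end{equation}

\textbf{Step 2. The derivative along the line.} Let $(s_0,s_1)$ be a component of $\{v'>0\}$, and put $b(s)=s+\ell(s)$ there. The intervals $(s,b(s))$ are nested, so $b$ is nonincreasing. For almost every $s$, $v(s)$ is a regular value of $v$, and then $b'(s)=-v'(s)/|v'(b(s))|$. Hence, as measures,
\[d\ell\leq-\Big(1+\frac{v'(s)}{|v'(b(s))|}\Big)ds .\]
Since $0\leq\ell\leq2$, integration by parts gives
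\begin{align*}
\int_{s_0}^{s_1}(-v'')\zeta&=-\frac14\int_{s_0}^{s_1}\ell\,d(v'^2)\\
&\leq\frac12v'(s_0+)^2-\frac14\int_{s_0}^{s_1}v'(s)^2\Big(1+\frac{v'(s)}{|v'(b(s))|}\Big)ds .
\end{align*}
Here $v'(s_0+)=0$ unless $s_0$ corresponds to a point of $\partial\Omega$. The components of $\{v'<0\}$ are treated symmetrically.

Sum over all components and use the coarea formula. For $(a,b)\in\mathcal I(c)$, write $v_a=v'(a)$ and $v_b=|v'(b)|$. Apart from the boundary terms, the total is at most
\begin{align*}
-\frac14\int_0^\infty\sum_{\mathcal I(c)}\Big(v_a+v_b+\frac{v_a^2}{v_b}+\frac{v_b^2}{v_a}\Big)dc&\leq-\frac12\int_0^\infty\sum_{\mathcal I(c)}(v_a+v_b)\,dc\\
&=-\frac12\int v'^2 .
\end{align*}
Integrating over all lines, we obtain
\[\int(-\partial_1^2w)\,\zeta\leq-\frac12\int|\partial_1w|^2+\frac12\int_{\partial\Omega}|\nabla w|^2 .\]
Adding \eqref{transverse} for $j=2,\dots,n$ proves the lemma.\qed

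\section{Proof of Lemma \ref{lem entropy}}\label{appB}

By homogeneity we may assume $\int\mu=1$. For $0<\sigma\leq1$ put
\[\varrho=1+P_\sigma\mu,\qquad A=\frac{I/n+P_\sigma B}\varrho,\qquad\phi=\log\varrho,\]
and
\[f=\dv\big(\varrho(I/m-A)\big)=\dv P_\sigma\Big(\frac\mu mI-B\Big).\]
Then $A\geq0$ and $\tr A=1$. The functions $\varrho-1$ and $A-I/n$, and their derivatives, have Gaussian decay. This justifies the integrations by parts below.

\textbf{Step 1. Heat flow estimates.} Define
\[\mathcal H(\sigma)=\int\varrho\log\varrho,\qquad\mathcal G(\sigma)=\int\varrho|\nabla\phi|^2,\qquad\mathcal J(\sigma)=\int\varrho|\nabla A|^2 .\]
Both $\varrho$ and $\varrho A$ solve the heat equation. Therefore $\mathcal H'=-\mathcal G$ and $\frac d{d\sigma}\int\varrho|A-I/n|^2=-2\mathcal J$. Since $\varrho|A-I/n|^2\leq P_\sigma\mu$, we have
\begin{equation}\label{Jbound}
\int_0^1\mathcal J\,d\sigma\leq\frac12,\qquad\mathcal H(1)\leq C .
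\end{equation}
Differentiating the heat kernel twice and using the Cauchy-Schwarz inequality gives Hamilton's matrix inequality \cite{H}, in the form
\begin{equation}\label{Hamilton}
\varrho\,\nabla^2\phi\geq-\frac{P_\sigma\mu}{2\sigma}\,I .
\end{equation}
In particular $\mathcal G=-\int\varrho\Delta\phi\leq\frac n{2\sigma}$. Finally,
\[|\nabla G(z,\sigma)|\leq C\sigma^{-1/2}(1+|\log\sigma|)\,G(z,\sigma)+C,\]
as one sees by separating the cases $|z|\leq C\sqrt\sigma(1+|\log\sigma|)$ and its opposite. Hence
\begin{equation}\label{gradphi}
\|\nabla\phi\|_\infty\leq C\sigma^{-1/2}(1+|\log\sigma|).
\end{equation}

\textbf{Step 2. An upper bound for the entropy.} At most two eigenvalues of $A$ exceed $\frac13$, and $\frac1m>\frac13$. Take a continuous function $[0,1]\to[0,1]$ which vanishes on $[0,\frac13]$ and equals $1$ at $\frac1m$. Approximating it by polynomials, squaring and normalizing, we find a polynomial $\pi_1\geq0$, depending only on $n,m,\gamma$, with
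\[\pi_1(1/m)=1,\qquad\tr\pi_1(A)\leq2+\frac\gamma4 .\]
Write $1=\pi_1(t)+\pi_2(t)(\frac1m-t)$ with a polynomial $\pi_2$. Since $(I/m-A)\nabla\varrho=f+\varrho\dv A$,
\[\mathcal G=\int\nabla\varrho\cdot\pi_1(A)\nabla\phi+\int\pi_2(A)\nabla\phi\cdot(f+\varrho\dv A).\]
Integrate the first term by parts and use \eqref{Hamilton}. Since $\mathcal G\leq\frac n{2\sigma}$, we get
\begin{align*}
\mathcal G&\leq\frac{2+\gamma/4}{2\sigma}+C\sqrt{\mathcal G\mathcal J}+C\|\nabla\phi\|_\infty\|f\|_1\\
&\leq\frac{2+\gamma/2}{2\sigma}+C\mathcal J+C\|\nabla\phi\|_\infty\|f\|_1 .
\end{align*}
Integration over $(r^2,1)$, with \eqref{Jbound} and \eqref{gradphi}, gives
\begin{equation}\label{entropy}
\mathcal H(r^2)\leq\Big(2+\frac\gamma2\Big)|\log r|+C(1+F).
\end{equation}

\textbf{Step 3. Conclusion.} Let $\sigma=r^2$. If $x$ lies in a cube which is not light, then $\varrho(y)\geq cr^{-2-\gamma}\exp(-|x-y|^2/(2r^2))$ for all $y$. Hence
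\[P_\sigma\phi(x)\geq(2+\gamma)|\log r|-C .\]
Also $\phi\geq0$ everywhere. If $\vartheta$ is the total $\mu$-mass of the light cubes, then
\[\mathcal H(r^2)\geq\int\phi\,P_\sigma\mu=\int\mu\,P_\sigma\phi\geq(1-\vartheta)(2+\gamma)|\log r|-C .\]
Comparison with \eqref{entropy} gives $\frac\gamma2\leq(2+\gamma)\vartheta+C(1+F)/|\log r|$, which is the assertion.\qed

\end{document}
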